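\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{mathrsfs}
\newcommand{\ud}[0]{\,\mathrm{d}}
\newcommand{\eps}[0]{\varepsilon}
\newcommand{\bddlin}[0]{\mathscr{L}}
\newcommand{\rbound}[0]{\mathscr{R}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Babs}[1]{\Big|#1\Big|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\BNorm}[2]{\Big\|#1\Big\|_{#2}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Walsh type, Fourier type and multipliers]{Walsh type, Fourier type, and the operator-valued Mihlin--H\"ormander theorem}
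\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{42B15, 46B20 (Primary); 43A25, 46B09 (Secondary)}
\keywords{Fourier type, Walsh type, Fourier multiplier, type and cotype of Banach spaces}

\begin{abstract}
If a Banach space has Walsh type $r$, or Fourier type $r$ with respect to any one infinite locally compact abelian group, then it has the classical Fourier type $s$ for every $s<r$. For Walsh type $r\in(1,2)$ and $s=r$, the worst possible loss on polynomials of degree $N$ is $\exp(\Theta(\sqrt{\log N}))$. In the operator-valued Mihlin--H\"ormander theorem on $L^p(\R^n;X)$, Fourier type can be dispensed with: for every infinite-dimensional UMD space, the critical number of $R$-bounded derivatives is $n(1/\min(p,t)-1/\max(p,q))$, where $t$ and $q$ are the type and cotype indices of $X$. This improves the theorem of Girardi and Weis and answers a question of Hyt\"onen.
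\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ has Fourier type $r\in[1,2]$, a notion due to Peetre \cite{Peetre}, if the Fourier transform maps $L^r(\R^n;X)$ boundedly into $L^{r'}(\R^n;X)$. This exponent governs the smoothness that is traditionally required of a symbol $m$ with values in $\bddlin(X)$ in order to bound the operator $T_mf=(m\hat f)^{\vee}$. Girardi and Weis proved that Mihlin estimates for $\floor{n/r}+1$ derivatives suffice on the $X$-valued Besov spaces \cite{GW:Besov}. They also suffice on $L^p(\R^n;X)$, $1<p<\infty$, if $X$ is a UMD space and the estimates hold in the sense of $R$-boundedness \cite{GW}. (See \cite{HNVW1,HNVW2} for these notions.) For scalar symbols, Hyt\"onen \cite{Hyt:new} lowered the order to $\floor{n/\max(t,q')}+1$, where $t$ is a type and $q$ a cotype of $X$, and he asked whether the same is possible for operator-valued ones.

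Unlike type and cotype, Fourier type refers to a particular group. It makes sense on every locally compact abelian group \cite{Milman}, and on the Cantor group it is called Walsh type. How these conditions compare is an old problem; see \cite{Andersson,GKKT,PW}. Walsh type $r$ implies type $r$ and cotype $r'$, and hence Fourier type $s$ for $1/s>2/r-1/2$, which says nothing when $r\leq 4/3$. A theorem of Bourgain \cite{Bourgain:HY} always gives some $s>1$, but this $s$ depends on the type constant. (Both results can be found in \cite[Sec.~13.1]{HNVW3}.)

My first aim is to show that nothing is lost in the exponent: \emph{Fourier type $r$ on any infinite group implies the classical Fourier type $s$ for all $s<r$} (Theorem~\ref{thm:main}). Thus, for every Banach space, the Euclidean group has the best Hausdorff--Young exponent among all infinite locally compact abelian groups. I also determine what happens at $s=r<2$. If the Walsh type constant is at most $W$, then the Hausdorff--Young constant for trigonometric polynomials of degree $N\geq W\geq2$ is at most $\exp(C\sqrt{\log W\log N})$, and this is optimal apart from the value of $C$ (Theorem~\ref{thm:loss}).

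The idea is that the fast Fourier transform on $(\Z/2^k\Z)^d$ takes only $k$ Walsh transforms, however large $d$ may be, whereas a polynomial of degree $2^{kd}$ in one variable can be traded for one of degree $2^k$ in $d$ variables at the cost $C^d$. A similar trade between degree and dimension is made by Harvey and van der Hoeven in their algorithm for integer multiplication \cite{HvdH}. The matching lower bound comes from additive combinatorics.

My second aim is to find the correct order in the $L^p$ theorem of Girardi and Weis. It turns out not to involve Fourier type: in every infinite-dimensional UMD space, \emph{the critical number of $R$-bounded derivatives is}
\begin{equation*}
  n\Big(\frac{1}{\min(p,t_X)}-\frac{1}{\max(p,q_X)}\Big),
\end{equation*}
where $t_X$ is the supremum of the types and $q_X$ the infimum of the cotypes of $X$ (Theorem~\ref{thm:mult}). The order proposed in \cite{Hyt:new} is therefore sufficient when $t\leq p\leq q$, but to cover all $p\in(1,\infty)$, one has to replace $\max(t,q')$ by $\min(t,q')$. The proof diagonalizes a convolution inside a Gaussian sum. This device, and the resulting exponent $1/t-1/q$, are familiar from the work of Rozendaal and Veraar \cite{RV} on multipliers between Besov spaces and of Rozendaal \cite{Roz} on functional calculus; see also \cite{HV}. Here it is applied to all dyadic scales at once, with the help of Bourgain's translation lemma.

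Two things remain undecided. I do not know whether, conversely, Fourier type $r$ implies Walsh type $s$ for all $s<r$, and I do not treat symbols whose smoothness is exactly critical.

\section{Different Fourier types}

All Banach spaces are complex, $e(\theta):=e^{i2\pi\theta}$, $\T:=\R/\Z$, and $\Z_N:=\Z/N\Z$. A space $X$ has Fourier type $r$ with respect to a locally compact abelian group $G$ if the Fourier transform is bounded from $L^r(G;X)$ to $L^{r'}(\hat G;X)$. The following facts are standard \cite{Andersson,GKKT}.
\begin{itemize}
\item The groups $\R^n$, $\T$ and $\Z$ all define the same notion, the classical one, and $X$ has it if and only if $X^*$ does.
\item The property passes from $G$ to its direct factors, its open subgroups, and its quotients by compact subgroups. It implies that $X^*$ has Fourier type $r$ with respect to $\hat G$.
\end{itemize}

If $G$ is discrete, I give $G$ the counting measure and $\hat G$ the probability measure, write $\hat f(\chi)=\sum_af(a)\chi(a)$, and let $\varphi_r(G,X)$ be the norm of $f\mapsto\hat f$ from $\ell^r(G;X)$ to $L^{r'}(\hat G;X)$. The Walsh type constant is
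\begin{equation*}
  w_r(X):=\sup_d\varphi_r(\Z_2^d,X).
\end{equation*}
Finally, $\Phi_r(N,X)$ is the best constant in
\begin{equation*}
  \BNorm{\sum_{k=0}^{N-1}x_ke(k\,\cdot)}{L^{r'}(\T;X)}\leq\Phi_r(N,X)\Big(\sum_{k=0}^{N-1}\Norm{x_k}{}^r\Big)^{1/r},
\end{equation*}
so that the classical Fourier type $r$ means that $\sup_N\Phi_r(N,X)<\infty$.

The two lemmas of this section are essentially known, and the proofs are included to keep the paper self-contained. The first is one step of the fast Fourier transform.

\begin{lemma}\label{lem:FFT}
If $H$ is a subgroup of a finite abelian group $G$, then $\varphi_r(G,X)\leq\varphi_r(H,X)\varphi_r(G/H,X)$.
\end{lemma}

\begin{proof}
Fix a representative $a_c$ of each $c\in G/H$, and an extension $\tilde\chi\in\hat G$ of each $\chi\in\hat H$. Every character of $G$ is uniquely of the form $\tilde\chi\omega$, where $\omega$ is a character of $G/H$. With $f_c:=f(a_c+\cdot)|_H$, one has
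\begin{equation*}
  \hat f(\tilde\chi\omega)=\sum_{c\in G/H}\omega(c)\tilde\chi(a_c)\hat f_c(\chi).
\end{equation*}
Apply the inequality on $G/H$ for fixed $\chi$, then Minkowski's inequality ($r\leq r'$), and then the inequality on $H$ for fixed $c$.
\end{proof}

Fix $\psi\in\mathscr S(\R)$ with $\hat\psi=1$ on $[-1,1]$, and let $V_N(\theta):=\sum_{j\in\Z}N\psi(N(\theta+j))$. Then, with an absolute constant $C$,
\begin{equation}\label{eq:kernel}
  \int_{\T}V_N(\theta)e(k\theta)\ud\theta=1\quad(\abs{k}\leq N),\qquad
  \abs{V_N(\theta)}\leq\frac{CN}{(1+N\operatorname{dist}(\theta,\Z))^2}.
\end{equation}
The second lemma removes a factor $N^{\eps}$. The method of random dilations in its proof is Bourgain's \cite{Bourgain:HY}.

\begin{lemma}\label{lem:removal}
Let $1<r\leq2$. If $\Phi_r(N,X)\leq C_\eps N^{\eps}$ for all $\eps>0$ and all $N$, then $X$ has Fourier type $s$ for every $s\in(1,r)$.
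\end{lemma}

\begin{proof}
Let $(Y,Z)$ be either $(X,X^*)$ or $(X^*,X)$, let $1<s\leq 2$, and suppose that
\begin{equation}\label{eq:hashIn}
  \BNorm{\sum_{k=0}^{N-1}z_ke(k\,\cdot)}{L^2(\T;Z)}\leq D\Big(\sum_{k=0}^{N-1}\Norm{z_k}{}^s\Big)^{1/s}
\end{equation}
for all $z_k\in Z$. I claim that then, for any set $A\subset\Z$ of $N$ elements and any $y_a\in Y$,
\begin{equation}\label{eq:hashOut}
  \BNorm{\sum_{a\in A}y_ae(a\,\cdot)}{L^{s'}(\T;Y)}\leq CDN^{1/s}\max_{a\in A}\Norm{y_a}{}.
\end{equation}
Assume that $\Norm{y_a}{}\leq1$, and call the polynomial on the left $P$. For $a\neq b$, the map $(x,\beta)\mapsto(x-a\beta,x-b\beta)$ preserves the measure of $\T^2$, and hence
\begin{equation*}
  \int_{\T}\BNorm{\sum_{a\in A}\abs{V_N(\cdot-a\beta)}}{2}^2\ud\beta\leq N\Norm{V_N}{2}^2+N^2\Norm{V_N}{1}^2\leq(CN)^2.
\end{equation*}
Fix a $\beta$ for which the integrand is at most $(CN)^2$. For every $\theta$, the function $u_\theta:=\sum_ay_ae(a\theta)V_N(\cdot-a\beta)$ then has norm at most $CN$ in $L^2(\T;Y)$. By \eqref{eq:kernel},
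\begin{equation*}
  P(\theta+k\beta)=\int_{\T}u_\theta(x)e(kx)\ud x,\qquad0\leq k<N.
\end{equation*}
Pairing these vectors with $z_k\in Z$ and using \eqref{eq:hashIn} shows that
\begin{equation*}
  \sum_{k=0}^{N-1}\Norm{P(\theta+k\beta)}{}^{s'}\leq(CDN)^{s'},
\end{equation*}
and integration over $\theta$ gives \eqref{eq:hashOut}.

The claim is now used twice. Since $r'\geq2$, \eqref{eq:hashIn} holds for $Z=X$, the exponent $r$, and $D=C_\eps N^\eps$. Thus, for all finite $A\subset\Z$,
\begin{equation*}
  \BNorm{\sum_{a\in A}x_a^*e(a\,\cdot)}{L^2(\T;X^*)}\lesssim_\eps\abs{A}^{1/r+\eps}\max_{a\in A}\Norm{x_a^*}{}.
\end{equation*}
Let $1<s<r$, and take a finite sequence in the unit ball of $\ell^s(X^*)$. Listing its terms by decreasing norm, split it into groups of at most $2^i$ terms, each term of norm at most $2^{-i/s}$, for $i=0,1,\ldots$. As $\sum_i2^{i(1/r+\eps-1/s)}<\infty$ for small $\eps$, it follows that \eqref{eq:hashIn} holds for $Z=X^*$ and the exponent $s$, with $D$ independent of $N$. So \eqref{eq:hashOut} holds in $Y=X$ for every $s\in(1,r)$.

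This says that, for any fixed unit vectors $x_a\in X$, the sublinear operator $(c_a)\mapsto\Norm{\sum_ac_ax_ae(a\,\cdot)}{X}$ is bounded from $\ell^{s,1}$ to $L^{s'}(\T)$ for every $s\in(1,r)$, uniformly in the $x_a$. Since $s\leq s'$, the Marcinkiewicz interpolation theorem improves $\ell^{s,1}$ to $\ell^s$.
\end{proof}

\section{The main result}

\begin{theorem}\label{thm:main}
Let $1<r\leq2$, and let the Banach space $X$ have Fourier type $r$ with respect to some infinite locally compact abelian group. Then $X$ has the classical Fourier type $s$ for every $s\in(1,r)$. This holds in particular if $X$ has Walsh type $r$. Moreover, if $w_r(X)\leq W$ and $2\leq W\leq N$, then, with an absolute constant $C$,
\begin{equation}\label{eq:upper}
  \Phi_r(N,X)\leq\exp\big(C\sqrt{\log W\log N}\big).
\end{equation}
\end{theorem}

\begin{proof}
The essential case is that, for some prime $\ell$, one has $\varphi_r(\Z_\ell^d,X)\leq W$ for all $d$. I first prove \eqref{eq:upper} under this assumption, and turn to general groups at the end.

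Let $k,d\geq1$ and $M:=\ell^k$. The subgroups $\ell^j\Z_M^d$, $j=0,\ldots,k$, form a chain whose successive quotients are isomorphic to $\Z_\ell^d$. By Lemma~\ref{lem:FFT},
\begin{equation*}
  \varphi_r(\Z_M^d,X)\leq W^k,
\end{equation*}
whatever the value of $d$. Consider a polynomial
\begin{equation*}
  Q(y)=\sum_{a\in\{0,\ldots,M-1\}^d}F(a)e(a\cdot y),\qquad y\in\T^d.
\end{equation*}
For a fixed $y$, the vectors $Q(y+b/M)$, $b\in\Z_M^d$, are the Fourier transform on $\Z_M^d$ of $a\mapsto F(a)e(a\cdot y)$. Averaging the inequality for this function over $y$ gives
\begin{equation}\label{eq:box}
  \Norm{Q}{L^{r'}(\T^d;X)}\leq W^k\Norm{F}{\ell^r}.
\end{equation}

Now let $P(\theta)=\sum_{0\leq j<M^d}x_je(j\theta)$. Expanding the frequencies in base $M$, put $F(a):=x_{a_1+a_2M+\ldots+a_dM^{d-1}}$. Then
\begin{equation*}
  P(\theta)=Q(\theta,M\theta,\ldots,M^{d-1}\theta).
\end{equation*}
The decisive point is that this curve visits each cube of side $1/M$ for the same length of time, so that restricting $Q$ to it costs only a constant per dimension. Indeed, \eqref{eq:kernel} gives $Q=Q*(V_M\otimes\cdots\otimes V_M)$ and $\Norm{V_M}{1}\leq C$, and so by H\"older's inequality
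\begin{equation}\label{eq:pointwise}
  \Norm{P(\theta)}{}^{r'}\leq C^{d(r'-1)}\int_{\T^d}\Norm{Q(y)}{}^{r'}\prod_{i=1}^d\abs{V_M(M^{i-1}\theta-y_i)}\ud y.
\end{equation}
Modulo $1$, the point $M^{i-1}\theta$ lies in $I_b:=[b/M,(b+1)/M)$, where $b$ is the $i$th digit of $\theta\in[0,1)$ in base $M$. These digits are independent and uniformly distributed. Hence, for every $y\in\T^d$,
\begin{equation*}
  \int_0^1\prod_{i=1}^d\abs{V_M(M^{i-1}\theta-y_i)}\ud\theta
  \leq\prod_{i=1}^d\Big(\frac1M\sum_{b=0}^{M-1}\sup_{x\in I_b}\abs{V_M(x-y_i)}\Big)\leq C^d,
\end{equation*}
by the decay in \eqref{eq:kernel}. Integrating \eqref{eq:pointwise} gives $\Norm{P}{r'}\leq C^d\Norm{Q}{r'}$, and together with \eqref{eq:box} this proves that
\begin{equation*}
  \Phi_r(\ell^{kd},X)\leq C^dW^k.
\end{equation*}
Choose
\begin{equation*}
  k:=\big\lceil\sqrt{\log_2N/\log_2W}\,\big\rceil,\qquad d:=\big\lceil\sqrt{\log_2N\cdot\log_2W}\,\big\rceil.
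\end{equation*}
Then $\ell^{kd}\geq N$. Both square roots are at least $1$ when $2\leq W\leq N$, so rounding at most doubles them, and \eqref{eq:upper} follows. Its right side is $O(N^\eps)$ for every $\eps>0$, so $X$ has Fourier type $s$ for all $s<r$ by Lemma~\ref{lem:removal}.

Let finally $X$ have Fourier type $r$ with respect to an arbitrary infinite $G$. By the structure theorem, $G=\R^n\times G_0$, where $G_0$ has a compact open subgroup $K$. If $n\geq1$, there is nothing to prove. Otherwise one of the discrete groups $G/K$ and $\hat K$ is infinite, so after replacing $X$ by $X^*$ if necessary, I may assume that $G$ is discrete. If $G$ has bounded exponent, then it is a direct sum of cyclic groups, and it contains $\Z_\ell^d$ for a fixed prime $\ell$ and all $d$. This is the case treated above. If not, then $G$ contains either $\Z$, or $\Z_M$ for arbitrarily large $M$. In both cases $\varphi_r(\Z,X)\leq\varphi_r(G,X)$, in the second one by the convergence of Riemann sums.
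\end{proof}

\section{The size of the loss}

The square root in \eqref{eq:upper} arose from balancing two errors, and one might suspect that it could be improved. It cannot. The reason is a Hausdorff--Young inequality with mixed norms, which is classical for $s\leq r$ \cite{BP} and fails for $s>r$ when $G=H\neq\{0\}$. The use of the dilation $x\mapsto2x$ to tell two kinds of groups apart is familiar in additive combinatorics; see for instance \cite{GMT}.

\begin{lemma}\label{lem:mixed}
For every $r\in(1,2)$ there is an $s\in(r,2)$ such that
\begin{equation*}
  \Norm{\hat f}{L^{s'}(\hat G;L^{r'}(\hat H))}\leq\Norm{f}{\ell^s(G;\ell^r(H))}
\end{equation*}
whenever $G=\Z_2^d$, $H$ is an abelian group of odd order, and $f:G\times H\to\C$.
\end{lemma}

\begin{proof}
By interpolation \cite{BP} with the cases $r=s=1$ and $r=s=2$, it is enough to treat $r=4/3$. For a finite subset $A$ of an abelian group, let $\mathsf E(A)\leq\abs{A}^3$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. The Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite[Secs.~2.5 and 6.5]{TV} provide an absolute constant $B\geq1$ with the following property: if $K\geq2$ and $\mathsf E(A)\geq\abs{A}^3/K$, then some $S\subset A$ satisfies
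\begin{equation}\label{eq:BSG}
  \abs{S}\geq K^{-B}\abs{A},\qquad\abs{S+S+S}\leq K^B\abs{S}.
\end{equation}

Let $E\subset G\times H$ meet at most $u$ of the fibres $\{a\}\times H$, each in at most $v$ points, and let $\pi_G,\pi_H$ be the coordinate projections. For $S\subset E$, the set $S+S+S$ contains $S+\{(0,2h):h\in\pi_HS\}$. Since doubling is injective on $H$,
\begin{equation*}
  \abs{S+S+S}\geq\abs{\pi_GS}\,\abs{\pi_HS}\geq\abs{S}\,\abs{\pi_HS}/v.
\end{equation*}
So \eqref{eq:BSG} forces $\abs{\pi_HS}\leq K^Bv$. Start with $A=E$, and remove such a set $S$ from $A$ for as long as $\mathsf E(A)>(uv)^3/K$. At each step $uv/K\leq\abs{A}\leq uv$, so \eqref{eq:BSG} applies, and there are at most $K^{B+1}$ steps. The result is a partition $E=E_0\cup E_1$ with
\begin{equation*}
  \mathsf E(E_0)\leq(uv)^3/K,\qquad\abs{\pi_HE_1}\leq K^{2B+1}v.
\end{equation*}

Suppose that $\abs{f}\leq1_E$. Put $F(\chi):=\Norm{\hat f(\chi,\cdot)}{L^4(\hat H)}$, and define $F_i$ in the same way from $f1_{E_i}$. Then $\Norm{F_0}{4}^4\leq\mathsf E(E_0)$. The Hausdorff--Young and H\"older inequalities on $H$, followed by Plancherel's theorem on $G$, give
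\begin{equation*}
  \Norm{F_1}{2}^2\leq\abs{\pi_HE_1}^{1/2}\abs{E_1}\leq K^{B+1}uv^{3/2}.
\end{equation*}
For $0<\lambda\leq1$, Chebyshev's inequality now yields
\begin{equation*}
  \abs{\{F>2\lambda uv^{3/4}\}}\leq u^{-1}\big(K^{-1}\lambda^{-4}+K^{B+1}\lambda^{-2}\big)\lesssim u^{-1}\lambda^{-4+\eps}
\end{equation*}
with the choices $K:=2\lambda^{-\eps}$ and $\eps:=2/(B+2)$. Also $F\leq\sum_a\Norm{f(a,\cdot)}{4/3}\leq uv^{3/4}$ everywhere. With $s':=4-\eps/2$, integration over $\lambda$ shows that
\begin{equation}\label{eq:restricted}
  \Norm{F}{s'}\lesssim u^{1/s}v^{3/4}.
\end{equation}

Let then $f$ have norm one in $\ell^s(G;\ell^{4/3}(H))$, and put $L:=\abs{G}\abs{H}$. The values with $\abs{f}<1/L$ contribute at most $1$ to $\abs{\hat f}$. Sort the other points according to the dyadic size $2^{-i}$ of $\abs{f}$, and then according to the dyadic size $v$ of the fibre of this level set in which they lie. There are $O(\log^2(2L))$ classes, and a class which meets $u$ fibres satisfies $2^{-i}u^{1/s}v^{3/4}\lesssim1$. Hence \eqref{eq:restricted} proves the lemma up to a factor $C\log^2(2L)$. Apply this to the tensor power $f^{\otimes k}$ on $G^k\times H^k$, take $k$th roots, and let $k\to\infty$ to remove the factor.
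\end{proof}

\begin{theorem}\label{thm:loss}
For every $r\in(1,2)$ there is a $c>0$ with the following property. If $N\geq3$ and $2\leq W\leq N$, then some finite-dimensional space $X$ satisfies
\begin{equation*}
  w_r(X)\leq W,\qquad\Phi_r(N,X)\geq\frac2\pi\exp\big(c\sqrt{\log W\log N}\big).
\end{equation*}
The UMD constant of $X$ is bounded in terms of $r$ only.
\end{theorem}

\begin{proof}
Take $s$ from Lemma~\ref{lem:mixed}, and set
\begin{equation*}
  \kappa:=\frac1r-\frac1s,\qquad
  \delta:=\min\Big(\sqrt{\frac\kappa2},\frac1{2r'}\Big)\sqrt{\frac{\log W}{\log N}},\qquad
  \frac1q:=\frac1{r'}-\delta.
\end{equation*}
Let $M\in\{N-1,N\}$ be odd, let $H:=\Z_M$, and let $X$ be $\C^H$ with the norm
\begin{equation*}
  \Norm{x}{X}:=\max\big(\Norm{x}{\ell^r(H)},\Norm{\hat x}{L^q(\hat H)}\big).
\end{equation*}
This is a subspace of $\ell^r\oplus L^q$ with $r'\leq q\leq2r'$, which accounts for the UMD constant.

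Let $G=\Z_2^d$, and recall that $L^a$ has Fourier type $\min(a,a')$ with constant one on every group. This takes care of the first component of the norm. For the second, view $f:G\to X$ as a function on $G\times H$, and consider its full Fourier transform as a map
\begin{equation*}
  \ell^a(G;X)\to L^{a'}(\hat G;L^q(\hat H)).
\end{equation*}
For $1/a=1/q'=1/r+\delta$, its norm is at most $1$, by the Fourier type of $L^q$. For $1/a=1/s=1/r-\kappa$, its norm is at most $N^\delta$, by Lemma~\ref{lem:mixed} and the inequality $\Norm{\ }{L^q(\hat H)}\leq M^{\delta}\Norm{\ }{L^{r'}(\hat H)}$. By the Riesz--Thorin theorem, its norm for $a=r$ is at most $N^{\delta^2/(\delta+\kappa)}\leq\sqrt W$. The two components together give $w_r(X)\leq2^{1/r'}\sqrt W\leq W$.

On the other hand, the vectors $x_k:=1_{\{k\}}$, $0\leq k<M$, have norm one. For each $\theta$, the vector $\sum_kx_ke(k\theta)$ is the function $k\mapsto e(k\theta)$. At the nearest frequency of $\Z_M$, its Fourier transform has modulus at least $2M/\pi$. Therefore
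\begin{equation}\label{eq:test}
  \BNorm{\Big(\sum_{k=0}^{M-1}x_ke(k\theta)\Big)^{\wedge}}{L^q(\hat H)}\geq\frac2\pi M^{1/q'}.
\end{equation}
Since $1/q'=1/r+\delta$, it follows that $\Phi_r(N,X)\geq\frac2\pi M^\delta\geq\frac2\pi N^{\delta/2}$.
\end{proof}

By Minkowski's inequality, the bound $w_r\leq2$ passes to $\ell^2$-sums. Summing these spaces over $N$ shows that the growth in \eqref{eq:upper} is attained in a single UMD space, so that $s=r$ cannot be allowed in Theorem~\ref{thm:main} when $r<2$.

\section{The multiplier theorem}

Write $\tau_hm:=m(\cdot-h)$, and $\Delta_h^\alpha:=\prod_{i:\alpha_i=1}(I-\tau_{h_ie_i})$ for $\alpha\in\{0,1\}^n$. As in \cite{Hyt:Mihlin,Hyt:new}, a symbol $m:\R^n\setminus\{0\}\to\bddlin(X)$ satisfies the $R$-bounded Mihlin--H\"older condition of order $\gamma\in(0,1]$ if
\begin{equation}\label{eq:MH}
  \rbound\big(\{\abs{\xi}^{\abs{\alpha}\gamma}\abs{h^\alpha}^{-\gamma}\Delta_h^\alpha m(\xi):\abs{\xi}>2\abs{h},\ h^\alpha\neq0\}\big)<\infty
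\end{equation}
for all $\alpha\in\{0,1\}^n$. By \cite[Secs.~2 and 4]{Hyt:new}, this follows if
\begin{equation}\label{eq:Mih}
  \rbound\big(\{\abs{\xi}^{\abs{\alpha}}\partial^\alpha m(\xi):\xi\neq0\}\big)<\infty
\end{equation}
for all $\alpha\in\{0,1\}^n$ with $\abs{\alpha}\leq\ceil{n\gamma}$.

\begin{theorem}\label{thm:mult}
Let $X$ be a UMD space, $1<p<\infty$, and
\begin{equation*}
  \gamma_p:=\frac1{\min(p,t_X)}-\frac1{\max(p,q_X)}.
\end{equation*}
\begin{enumerate}
\item If \eqref{eq:MH} holds for some $\gamma>\gamma_p$, then $T_m$ is bounded on $L^p(\R^n;X)$. In particular, it suffices that \eqref{eq:Mih} holds for all $\alpha\in\{0,1\}^n$ with $\abs{\alpha}\leq\floor{n\gamma_p}+1$.
\item If $\dim X=\infty$, then \eqref{eq:MH} is not sufficient for any $\gamma<\gamma_p$. Neither is it sufficient that \eqref{eq:Mih} holds for all $\alpha\in\N^n$ with $\abs{\alpha}\leq\nu$, if $\nu<n\gamma_p$.
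\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \textup{(1)}]
Choose $t$ and $q$ such that $L^p$ spaces with values in $X$ have type $t$ and cotype $q$, and $1/t-1/q<\gamma$. Below, $\zeta_j$ and $\zeta_{j,k}$ are independent standard complex Gaussians, and $\Norm{\ }{p}$ includes the integration over the probability space. Since $q<\infty$, Gaussian and Rademacher sums are comparable.

Take a real $\phi\in C_c^\infty$, supported in $\{1/16\leq\abs{\xi}\leq1/4\}$, with $\sum_{j\in\Z}\phi(2^{-j}\xi)^2=1$ for $\xi\neq0$. Let $\hat f\in C_c^\infty(\R^n\setminus\{0\};X)$ and $\hat f_j:=\phi(2^{-j}\cdot)\hat f$. I need two results of Bourgain \cite[Theorem~3 and Lemma~10]{Bourgain:SI} (see \cite{GW} for $n>1$): the Littlewood--Paley inequalities
\begin{equation}\label{eq:LP}
  \BNorm{\sum_j\zeta_jf_j}{p}\lesssim\Norm{f}{p},\qquad\BNorm{\sum_jg_j}{p}\lesssim\BNorm{\sum_j\zeta_jg_j}{p},
\end{equation}
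and the translation estimate
\begin{equation}\label{eq:transl}
  \BNorm{\sum_j\zeta_j\tau_{2^{-j}y}g_j}{p}\lesssim\log(2+\abs{y})\BNorm{\sum_j\zeta_jg_j}{p},\qquad y\in\R^n.
\end{equation}
Here $(g_j)$ is any finite family with $\operatorname{supp}\hat g_j\subset2^j\operatorname{supp}\phi$.

Let $m_j$ be the $\Z^n$-periodization of $\phi\cdot m(2^j\cdot)$, so that $T_mf=\sum_jT_{m_j(2^{-j}\cdot)}f_j$. For every $h\in\R^n$ and $\alpha\in\{0,1\}^n$,
\begin{equation}\label{eq:periodic}
  \rbound\big(\{\Delta_h^\alpha m_j(\xi):j\in\Z,\ \xi\in\R^n\}\big)\lesssim\abs{h^\alpha}^\gamma.
\end{equation}
For small $h$ this follows from \eqref{eq:MH} and the product rule for differences, and a difference with a large step $h_i$ is simply estimated term by term.

Take $\psi_0\in\mathscr S(\R)$ with $\hat\psi_0(0)=1$ and $\operatorname{supp}\hat\psi_0\subset(-1,1)$, and put $\psi_k:=2^k\psi_0(2^k\cdot)-2^{k-1}\psi_0(2^{k-1}\cdot)$ for $k\geq1$. For $\mu\in\N^n$, the convolution of $m_j$ with $\psi_{\mu_1}\otimes\cdots\otimes\psi_{\mu_n}$ is a trigonometric polynomial
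\begin{equation*}
  m_{j,\mu}(\xi)=\sum_{l\in\Lambda}c_j(l)e(-l\cdot\xi),\qquad\Lambda:=\{l\in\Z^n:\abs{l_i}<2^{\mu_i}\text{ for all }i\}.
\end{equation*}
Since $\int\psi_k=0$ for $k\geq1$, the translation $\tau_{h_ie_i}$ in the convolution integral may be replaced by $\tau_{h_ie_i}-I$ whenever $\mu_i>0$. So \eqref{eq:periodic} gives
\begin{equation}\label{eq:pieces}
  \rbound\big(\{m_{j,\mu}(\xi):j\in\Z,\ \xi\in\R^n\}\big)\lesssim2^{-\abs{\mu}\gamma},
\end{equation}
and $m_j=\sum_\mu m_{j,\mu}$ uniformly.

Fix $\mu$, and let $g_j:=T_{m_{j,\mu}(2^{-j}\cdot)}f_j$. The translates $f_{j,k}:=\tau_{2^{-j}k}f_j$ and $g_{j,k}:=\tau_{2^{-j}k}g_j$, $k\in\Z^n$, are related by
\begin{equation*}
  g_{j,k}=\sum_{l\in\Lambda}c_j(l)f_{j,k+l}.
\end{equation*}
Identify the box $Q:=\{k\in\Z^n:\abs{k_i}<2^{\mu_i+1}\text{ for all }i\}$ with a product of cyclic groups, and define $\tilde g_{j,k}$, $k\in Q$, by the same formula with $k+l$ computed in this group. Then $\tilde g_{j,k}=g_{j,k}$ for $k\in\Lambda$, and for every character $k\mapsto e(k\cdot\xi)$ of $Q$,
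\begin{equation*}
  \sum_{k\in Q}e(k\cdot\xi)\tilde g_{j,k}=m_{j,\mu}(\xi)\sum_{k\in Q}e(k\cdot\xi)f_{j,k}.
\end{equation*}
A unitary transformation of the coefficients does not change the distribution of a Gaussian sum. Apply the normalized Fourier transform of $Q$ for each $j$, use \eqref{eq:pieces} at each point of $\R^n$, and transform back. The outcome is
\begin{equation}\label{eq:gauss}
  \BNorm{\sum_{k\in\Lambda}\sum_j\zeta_{j,k}g_{j,k}}{p}
  \leq\BNorm{\sum_{k\in Q}\sum_j\zeta_{j,k}\tilde g_{j,k}}{p}
  \lesssim2^{-\abs{\mu}\gamma}\BNorm{\sum_{k\in Q}\sum_j\zeta_{j,k}f_{j,k}}{p}.
\end{equation}

The inner sums for different $k$ are independent and symmetric, and $\abs{\Lambda}\eqsim\abs{Q}\eqsim2^{\abs{\mu}}$. By type $t$ and \eqref{eq:transl} with $y=k$,
\begin{equation*}
  \BNorm{\sum_{k\in Q}\sum_j\zeta_{j,k}f_{j,k}}{p}\lesssim2^{\abs{\mu}/t}(1+\abs{\mu})\BNorm{\sum_j\zeta_jf_j}{p}.
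\end{equation*}
By cotype $q$ and \eqref{eq:transl} with $y=-k$,
\begin{equation*}
  2^{\abs{\mu}/q}\BNorm{\sum_j\zeta_jg_j}{p}\lesssim(1+\abs{\mu})\BNorm{\sum_{k\in\Lambda}\sum_j\zeta_{j,k}g_{j,k}}{p}.
\end{equation*}
Combining these with \eqref{eq:gauss} and \eqref{eq:LP}, and summing over $\mu$, one arrives at
\begin{equation*}
  \Norm{T_mf}{p}\lesssim\sum_{\mu\in\N^n}(1+\abs{\mu})^22^{-\abs{\mu}(\gamma-1/t+1/q)}\Norm{f}{p}\lesssim\Norm{f}{p}.
\end{equation*}
The statement about derivatives is the case $\gamma=(\floor{n\gamma_p}+1)/n$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
Now let $t:=t_X$ and $q:=q_X$. A UMD space is $K$-convex, so $q_{X^*}=t'$. By the Maurey--Pisier theorem \cite{MP}, $\ell^q$ is finitely representable in $X$, and $\ell^{t'}$ in $X^*$. So for every $N$ there are unit vectors $y_k\in X$ and $x_k^*\in X^*$, indexed by $\Lambda:=\{0,\ldots,N-1\}^n$, such that, uniformly in $N$,
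\begin{equation}\label{eq:MP}
  \BNorm{\sum_kb_ky_k}{}\lesssim\Norm{b}{\ell^q},\qquad\BNorm{\sum_kb_kx_k^*}{}\lesssim\Norm{b}{\ell^{t'}}.
\end{equation}
Choose unit vectors $x_k\in X$ with $\pair{x_k}{x_k^*}=1$. Let $\Lambda_1:=\Lambda$ if $p\geq t$, let $\Lambda_2:=\Lambda$ if $p\leq q$, and let $\Lambda_i:=\{0\}$ otherwise. Put $M_i:=\abs{\Lambda_i}$.

Take $\eta\in\mathscr S(\R^n)$ with orthonormal integer translates and $\hat\eta\in C_c^\infty(\R^n\setminus\{0\})$. Then $\Norm{\sum_kz_k\tau_k\eta}{p}\eqsim\Norm{(z_k)}{\ell^p(X)}$. Take also $\rho\in C_c^\infty(\R^n\setminus\{0\})$ with $\rho\hat\eta=\hat\eta$. For signs $\eps_k=\pm1$, define
\begin{equation*}
\begin{split}
  m(\xi)x&:=\rho(\xi)M_1^{-1/t'}M_2^{-1/q}\sum_{k\in\Lambda_1}\eps_ke(-k\cdot\xi)\pair{x}{x_k^*}\sum_{l\in\Lambda_2}e(-l\cdot\xi)y_l,\\
  f&:=\sum_{k\in\Lambda_1}\eps_kx_k\tau_{-k}\eta.
\end{split}
\end{equation*}
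The average of $T_mf$ over all signs is $M_1^{1/t}M_2^{-1/q}\sum_{l\in\Lambda_2}y_l\tau_l\eta$. Hence, for some choice of the signs,
\begin{equation}\label{eq:big}
  \Norm{T_m}{\bddlin(L^p(\R^n;X))}\gtrsim M_1^{1/t-1/p}M_2^{1/p-1/q}=N^{n\gamma_p}.
\end{equation}

To estimate the $R$-bounds, let
\begin{equation*}
  v_i=M_2^{-1/q}\sum_{l\in\Lambda_2}b_{il}y_l,\qquad v_i^*=M_1^{-1/t'}\sum_{k\in\Lambda_1}b'_{ik}x_k^*,\qquad\abs{b_{il}},\abs{b'_{ik}}\leq1.
\end{equation*}
By \eqref{eq:MP} and Fubini's theorem, both $\sum_i\zeta_ic_iv_i$ and $\sum_i\zeta_ic_iv_i^*$ have $L^2$ norm $\lesssim\Norm{c}{\ell^2}$ for all scalars $c_i$. The first bound and the dual form of the second give
\begin{equation*}
  \BNorm{\sum_i\zeta_i\pair{z_i}{v_i^*}v_i}{L^2}\lesssim\Big(\sum_i\abs{\pair{z_i}{v_i^*}}^2\Big)^{1/2}\lesssim\BNorm{\sum_i\zeta_iz_i}{L^2},\qquad z_i\in X.
\end{equation*}
So these rank one operators are $R$-bounded, uniformly in $N$. By the product rule, the range of $N^{-\abs{\alpha}}\partial^\alpha m$ is $R$-bounded uniformly in $N$, for each $\alpha\in\N^n$. In particular, the constants in \eqref{eq:Mih} for $\abs{\alpha}\leq\nu$ are $O(N^\nu)$. Writing the differences with $\abs{h_i}\leq1/N$ as integrals of derivatives, one sees that the operators
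\begin{equation*}
  \Delta_h^\alpha m(\xi)\prod_{i:\alpha_i=1}\min(1,N\abs{h_i})^{-1}
\end{equation*}
are also uniformly $R$-bounded. As $\min(1,N\abs{h_i})\leq(N\abs{h_i})^\gamma$, the constants in \eqref{eq:MH} are $O(N^{n\gamma})$. If either condition in (2) were sufficient, the closed graph theorem would bound $\Norm{T_m}{}$ by a multiple of these constants, in contradiction with \eqref{eq:big} for large $N$.
\end{proof}

\section{Consequences and remarks}

Since the Mihlin--H\"ormander theorems leave some room in the exponent, their Fourier type hypothesis may be verified on any convenient group.

\begin{corollary}
Let $X$ have Fourier type $r\in(1,2]$ with respect to some infinite locally compact abelian group, for instance Walsh type $r$. Let $\nu:=\floor{n/r}+1$, and let $m\in C^\nu(\R^n;\bddlin(X))$ satisfy $\Norm{\partial^\alpha m(\xi)}{}\lesssim(1+\abs{\xi})^{-\abs{\alpha}}$ for $\abs{\alpha}\leq\nu$. Then $T_m$ is bounded on the Besov spaces $B^\sigma_{p,u}(\R^n;X)$ for all $\sigma\in\R$ and $p,u\in[1,\infty]$.
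\end{corollary}

\begin{proof}
For $s<r$ close to $r$, one has $\floor{n/s}=\floor{n/r}$, and $X$ has the classical Fourier type $s$ by Theorem~\ref{thm:main}. The conclusion is then the theorem of \cite{GW:Besov}.
\end{proof}

\begin{corollary}
Let $X$ be an infinite-dimensional UMD space. If \eqref{eq:Mih} holds for all $\alpha\in\{0,1\}^n$ with $\abs{\alpha}\leq\floor{n/\min(t_X,q_X')}+1$, then $T_m$ is bounded on $L^p(\R^n;X)$ for all $p\in(1,\infty)$. No order $\nu<n/\min(t_X,q_X')$ has this property.
\end{corollary}

\begin{proof}
The supremum of $\gamma_p$ over $p\in(1,\infty)$ is $1/\min(t_X,q_X')$.
\end{proof}

For example, when $X=\ell^4$ and $n=3$, the order $\floor{n/\max(t,q')}+1=2$ from \cite{Hyt:new} is insufficient for operator-valued symbols as soon as $p<12/11$. On the other hand, if $X$ is a commutative or noncommutative $L^p$ space, then $\floor{n\abs{1/p-1/2}}+1$ derivatives suffice on $L^p(\R^n;X)$, just as for $X=\C$.

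\begin{remark}
The last corollary improves on \cite{GW} even though it concerns all $p$ at once. Let $1<u<2$, and let $Y_N$ be the complex interpolation space midway between the norms $\Norm{x}{\ell^u}\geq\Norm{\hat x}{L^{u'}}$ on $\C^{\Z_N}$. By interpolation, the $Y_N$ are uniformly UMD, and both $Y_N$ and $Y_N^*$ have type $t$, where $1/t=1/(2u)+1/4$, with uniform constants. The computation \eqref{eq:test} shows that $\Phi_r(N,Y_N)\gtrsim N^{1/u-1/r}$. So the $\ell^2$-sum of the $Y_N$ is a UMD space with $\min(t_X,q_X')>4/3$ and no Fourier type above $u$. In this space $\floor{3n/4}+1$ derivatives suffice, while the theorem of \cite{GW} asks for $n$ of them when $u$ is close to $1$.
\end{remark}

\begin{remark}
Fourier type is also defined for operators between Banach spaces \cite{PW}, and there Theorem~\ref{thm:main} is false. By Lemma~\ref{lem:mixed}, the Fourier transforms $\ell^r(\Z_M)\to L^{r'}(\hat\Z_M)$, $M$ odd, have a Walsh type $s>r$ with constant one, while \eqref{eq:test} shows that they have no uniform Fourier type above $r$. It is therefore essential that the proof of Theorem~\ref{thm:main} feeds the output of one Walsh transform into the next, an unbounded number of times.
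\end{remark}

\end{document}
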